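\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\so}{\mathcal S_0}
\newcommand{\F}{\varPhi}
\newcommand{\Om}{\varOmega}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\epsilon}
\newcommand{\tv}{\tilde v}
\newcommand{\tw}{\tilde w}
\newcommand{\tf}{\tilde f}
\newcommand{\na}{\nabla}
\newcommand{\spd}[2]{\langle #1,#2\rangle}
\newcommand{\nnorm}[1]{|\mspace{-2mu}|\mspace{-2mu}|#1|\mspace{-2mu}|\mspace{-2mu}|}
\DeclareMathOperator{\graph}{graph}

\begin{document}
\title[Prescribed curvature and null lines]{Closed hypersurfaces of prescribed curvature and null lines in Lorentzian manifolds}
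\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A globally hyperbolic Lorentzian manifold with compact Cauchy hypersurfaces and without null lines contains a Cauchy hypersurface of constant mean curvature. Neither barriers, nor an energy condition, nor completeness are assumed. Conversely, if there is a null line, then some conformal metric has no such hypersurface. The existence theorem extends to strictly convex Weingarten hypersurfaces.
\end{abstract}
\maketitle

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $N$ be a connected, globally hyperbolic Lorentzian manifold of dimension $n+1$, $n\ge2$, with a compact Cauchy hypersurface. All data are smooth. We are interested in space-like Cauchy hypersurfaces $M\subset N$ whose mean curvature $H$, or some other curvature function $F$, is constant, or is prescribed up to a constant. Curvatures are taken with respect to the future directed normal $\nu$, so that $H=\operatorname{div}_M\nu$.

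The standard existence theorems assume a pair of ordered barriers. For the mean curvature they are due to Gerhardt \cite{G83}, see also \cite{Ba84,EH}. For strictly convex hypersurfaces with $F=f(x)$ or $F=f(x,\nu)$ they were proved by Gerhardt in \cite{G00,G02}. Some assumption is necessary: there are spacetimes without any Cauchy hypersurface of constant mean curvature, CMC for short. Bartnik \cite{Ba88} found examples with dust, and Chru\'sciel, Isenberg and Pollack \cite{CIP} found examples in vacuum. The question which spacetimes do have one is surveyed in \cite{DH}.

The general criteria known to us which do not postulate barriers all use a curvature condition. Bartnik \cite{Ba88} assumes that the Ricci tensor is non-negative on time-like vectors and that
\begin{equation}\label{bartnik}
N\setminus\big(I^+(p)\cup I^-(p)\big)\quad\text{is compact}
\end{equation}
for some point $p$, and he finds a CMC Cauchy hypersurface through $p$. Galloway and Ling assume future time-like completeness, together with either a sign of the time-like sectional curvatures \cite{GL1}, or a lower Ricci bound and a sufficiently expanding Cauchy hypersurface \cite{GL2}.

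We shall show that a condition on the causal structure alone is sufficient, and we shall determine the weakest such condition.

\subsection{The mean curvature}
A \emph{null line} is an inextendible null geodesic which is achronal. Up to parametrization, null lines depend only on the conformal class of the metric.

\begin{thm}\label{main}
The following statements are equivalent.
\begin{enumerate}[\upshape(i)]
\item $N$ contains no null line.
\item Every metric in the conformal class of $N$ admits a space-like Cauchy hypersurface of constant mean curvature.
\item For every $f\in C^\infty(N)$ there are a constant $c$ and a space-like Cauchy hypersurface with $H=f+c$.
\end{enumerate}
If $N$ contains a null line, then there is even a conformal metric in which $H$ takes both signs on every space-like Cauchy hypersurface.
\end{thm}

Thus every spacetime of this kind which lacks a CMC Cauchy hypersurface contains a null line, whatever field equations it satisfies. As an illustration, consider $I\times\so$ with the metric $-dt^2+\sigma$, where $I$ is an open interval and $(\so,\sigma)$ is a closed Riemannian manifold. All conformal metrics have a CMC Cauchy hypersurface if and only if the length of $I$ exceeds the diameter of $\so$.

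Null lines are very restricted under the null energy condition, and we obtain

\begin{cor}\label{nec}
Let $N$ be null geodesically complete, and let $\bar R_{\alpha\beta}k^\alpha k^\beta\ge0$ for all null vectors $k$. Then $N$ has a CMC Cauchy hypersurface, or it contains a smooth, achronal, totally geodesic null hypersurface which is closed as a subset. If the null generic condition holds, then $N$ has a CMC Cauchy hypersurface.
\end{cor}

\subsection{General curvature functions}
The existence part of Theorem \ref{main} is a special case of a local result. Let $t\colon N\to\R$ be a \emph{Cauchy temporal function}, i.e., a smooth surjective function with past directed time-like gradient whose level sets, the \emph{slices}, are Cauchy hypersurfaces. Put
\[
\Om=\{-1<t<1\},\qquad M_1=\{t=-1\},\qquad M_2=\{t=1\}.
\]
We consider the equation
\begin{equation}\label{eq}
\F_{|_M}=\tf(x,\nu)+c
\end{equation}
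for the pair $(M,c)$ in the following two cases.
\begin{enumerate}
\item[(H)] $\F=H$, and $\tf=f(x)$ is any function on $N$. Every space-like Cauchy hypersurface is called \emph{admissible}.
\item[(K)] $\F=\log F$ and $\tf=\log f(x,\nu)$, where $f>0$ and $F$ belongs to the class $(K^*)$ of Section \ref{curv}, e.g., $F$ is the Gaussian curvature. A space-like Cauchy hypersurface is \emph{admissible} if it is strictly convex, and the slices in $\bar\Om$ are assumed to be admissible.
\end{enumerate}
In case (K) the equation reads $F=e^cf$. Let $\bar\F(x)$ and $\bar\nu(x)$ be the value of $\F$ and the normal of the slice through $x$, and set
\begin{equation}
d(x)=\bar\F(x)-\tf(x,\bar\nu(x)).
\end{equation}
Strict barriers would mean $d>0$ on $M_1$ and $d<0$ on $M_2$. It turns out that the two boundary components need only be compared at causally unrelated points.

\begin{thm}\label{local}
In either case assume that
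\begin{equation}\label{pairs}
d(p)>d(q)\qquad\text{whenever } p\in M_1,\ q\in M_2\setminus J^+(p).
\end{equation}
Then \eqref{eq} has a smooth admissible solution $M\subset\Om$. More precisely, for every $0<s_0<1$ there is a set of solutions $(M,c)$, connected in the $C^2$-topology, one member of which meets $\{t=-s_0\}$ and one member of which meets $\{t=s_0\}$.
\end{thm}

If $M_2\subset J^+(p)$ for all $p\in M_1$, then \eqref{pairs} is void, and $f$ is arbitrary. In the absence of null lines every sufficiently large slab has this property.

The constant $c$ cannot be prescribed in general; in a product $\R\times\so$, for instance, the integral of $H\spd\nu{\partial_t}$ over $M$ vanishes. Under stronger causal assumptions, however, one can prescribe a point of $M$, or one can use barriers regardless of their order.

\begin{cor}\label{unordered}
Consider either of the two cases, and let $V$ be the set of points $p\in\Om$ with $M_1\subset I^-(p)$ and $M_2\subset I^+(p)$.
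\begin{enumerate}[\upshape(i)]
\item Every point of $V$ lies on a solution of \eqref{eq}. In particular, \eqref{bartnik} alone implies that $p$ lies on a CMC Cauchy hypersurface.
\item Let $M_+,M_-\subset V$ be admissible, in any relative position, with $\F\ge\tf$ on $M_+$ and $\F\le\tf$ on $M_-$. Then \eqref{eq} has a solution with $c=0$.
\end{enumerate}
\end{cor}

The derivative estimates which we use are stationary versions of those in \cite{G83,Ba84,G00,G02}. What is new in the existence proof is the $C^0$-estimate. We pay for the free constant $c$ with one non-local side condition, which couples the highest and the lowest point of $M$ so that a solution can reach $\partial\Om$ only by touching both components at once. For the converse we construct comparison functions from the past light cones of an observer.

Two limitations should be stated. The conformal metrics in the converse are not claimed to satisfy any energy condition, and a particular metric with null lines may well have CMC hypersurfaces. Also, we do not treat the curvatures $H_k$, $1<k<n$.

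The paper is arranged as follows. Sections \ref{curv} and \ref{not} contain the definitions and the basic identities. The side condition is introduced in Section \ref{aux}. A priori estimates are derived in Sections \ref{low} and \ref{c2}, and the existence results are proved in Section \ref{ex}. Manifolds with a null line are the subject of Section \ref{conv}.

\section{Curvature functions}\label{curv}

Let $\varGamma_+\subset\R^n$ be the open positive cone. A symmetric function $F$ on $\varGamma_+$ is also regarded as a function of positive definite symmetric tensors $(h_{ij})$ with eigenvalues $\ka_i$. Upper indices denote derivatives with respect to $h_{ij}$, and $(\tilde h^{ij})$ is the inverse of $(h_{ij})$. Apart from smoothness, the following definition is that of \cite{G00,G02}.

\begin{definition}
Let $F\in C^\infty(\varGamma_+)\cap C^0(\bar\varGamma_+)$ be symmetric and homogeneous of degree $d_0>0$, with $\partial F/\partial\ka_i>0$ in $\varGamma_+$ and $F=0$ on $\partial\varGamma_+$. It is of class $(K^*)$ if $\F=\log F$ satisfies
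\begin{equation}\label{K}
\F^{ij,kl}\eta_{ij}\eta_{kl}\le-\F^{ik}\tilde h^{jl}\eta_{ij}\eta_{kl}
\end{equation}
for all symmetric $(\eta_{ij})$, and if for some $\e_0>0$
\begin{equation}\label{Kstar}
\F^{ij}h_{ik}h^k_j\ge\e_0H.
\end{equation}
\end{definition}

This class contains the functions for which existence is proved in \cite{G02}, cf.\ Section~1 of that paper. By \eqref{K}, $\F$ is concave, and by homogeneity
\begin{equation}\label{euler}
\F^{ij}h_{ij}=d_0.
\end{equation}

\section{Notations and preliminary results}\label{not}

By a theorem of Bernal and S\'anchez \cite{BS}, every globally hyperbolic manifold has a Cauchy temporal function $t$. Its gradient lines yield a splitting $N=\R\times\so$ with
\begin{equation}\label{metric}
\bar g=e^{2\psi}\{-dt^2+\sigma_{ij}(t,x)\,dx^idx^j\}.
\end{equation}
Here $\so$ is compact and connected, and $t$ takes all real values on each inextendible causal curve. Ambient tensors carry Greek indices and are measured in the norm $\nnorm{\cdot}$ of the Riemannian metric obtained by changing the sign of $dt^2$. We write $\na$ for the ambient connection, $\Box$ for the trace of $\na^2$, and $C$ for constants which may change from line to line.

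We use the standard facts of causality theory \cite{HE}. The relation $q\in I^+(p)$ is open and the relation $q\in J^+(p)$ is closed. If $q\in J^+(p)\setminus I^+(p)$ and $q\neq p$, then $p$ and $q$ are joined by an achronal null geodesic.

\begin{lem}\label{tall}
If $N$ has no null line, then there is $T>0$ such that $\{t=T\}\subset I^+(p)$ for all $p\in\{t=-T\}$.
\end{lem}

\begin{proof}
Otherwise there are points $p_j\in\{t=-j\}$ such that $I^+(p_j)$ does not contain $\{t=j\}$. This slice is connected and meets $I^+(p_j)$, hence it contains a point of $J^+(p_j)\setminus I^+(p_j)$. We thus find achronal null geodesics $\gamma_j$ running from $\{t=-j\}$ to $\{t=j\}$. A subsequence of their normalized tangent vectors at $\{t=0\}$ converges. Let $\gamma$ be the inextendible null geodesic determined by the limit. Any two points of $\gamma$ are limits of points of the $\gamma_j$, so $\gamma$ is achronal, a contradiction.
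\end{proof}

A space-like Cauchy hypersurface is a graph $M=\{t=u(x)\}$ over $\so$. Conversely, future directed causal curves can cross a space-like graph only transversally and from below. Such a graph is therefore an \emph{acausal} Cauchy hypersurface.

We identify $u$ with $t_{|_M}$. Latin indices denote covariant derivatives in the induced metric $g_{ij}$, and $\|A\|^2=h_{ij}h^{ij}$. With our choice of the normal, which is opposite to that in \cite{G02}, the equations of Gau{\ss} and Weingarten are
\begin{equation}\label{gauss}
x^\alpha_{ij}=h_{ij}\nu^\alpha,\qquad \nu^\alpha_i=h^k_ix^\alpha_k.
\end{equation}
By the Codazzi equation, $h_{ij;k}-h_{ik;j}$ equals $\bar R_{\alpha\beta\gamma\delta}\nu^\alpha x^\beta_ix^\gamma_jx^\delta_k$ up to a sign which will not matter.

The tilt of $M$ is measured by $\tv=t_\alpha\nu^\alpha\ge e^{-\psi}$. On compact subsets of $N$, the vector $\nu$ and all unit tangent vectors of $M$ have norm $\nnorm\cdot$ at most $C\tv$. From \eqref{gauss} we get
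\begin{align}
\|Du\|^2&=\tv^2-e^{-2\psi},\label{du}\\
u_{ij}&=t_{\alpha\beta}x^\alpha_ix^\beta_j+\tv h_{ij},\label{uij}\\
\tv_i&=t_{\alpha\beta}x^\alpha_i\nu^\beta+h^k_iu_k,\label{vi}\\
\tv_{ij}&=\tv h^k_ih_{kj}+h^k_{i;j}u_k+t_{\alpha\beta\gamma}x^\alpha_i\nu^\beta x^\gamma_j+h_{ij}t_{\alpha\beta}\nu^\alpha\nu^\beta\label{vij}\\
&\qquad+t_{\alpha\beta}x^\beta_k\,(x^\alpha_ih^k_j+x^\alpha_jh^k_i).\notag
\end{align}
In the coordinates \eqref{metric}, $h_{ij}$ is a positive multiple of $\partial_i\partial_ju$ plus terms of lower order. Hence \eqref{eq} is elliptic at admissible $u$. Moreover, if $M$ touches a space-like hypersurface $M'$ from the future, then $h_{ij}\ge h'_{ij}$ at the point of contact.

\begin{rem}\label{chi}
In case (K), \eqref{uij} applied to the slices shows that $\na^2t$ is negative definite on the kernel of $dt$ in $\bar\Om$. For large $\lambda$ the Hessian
\[
\na^2\chi=\lambda\chi\,(\lambda\,dt\otimes dt-\na^2t)
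\]
of $\chi=e^{-\lambda t}$ is therefore positive definite in $\bar\Om$, cf.\ \cite{G00}. In particular there is $c_0>0$ with $\chi_{\alpha\beta}x^\alpha_ix^\beta_j\ge c_0g_{ij}$ on all space-like $M\subset\bar\Om$.
\end{rem}

\section{The auxiliary problem}\label{aux}

Until the end of the proof of Theorem \ref{local} we work under its assumptions. For $0\le\theta\le1$ define
\begin{equation}
f_\theta(x,\nu)=\theta\tf(x,\nu)+(1-\theta)\big(\bar\F(x)+t(x)\big).
\end{equation}
Given also $-1<s<1$, we look for an admissible $M=\graph u\subset\bar\Om$ and a constant $c$ such that
\begin{gather}
\F_{|_M}=f_\theta(x,\nu)+c,\label{auxeq}\\
\ell_s(u):=\tfrac{1+s}2\max u+\tfrac{1-s}2\min u-s=0.\label{side}
\end{gather}
The side condition forces $M$ to meet the slice $\{t=s\}$. It can be rewritten as
\begin{equation}\label{side2}
(1+s)(1-\max u)=(1-s)(1+\min u).
\end{equation}
On the slices, the defect $\bar\F-f_\theta(\cdot,\bar\nu)$ equals
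\begin{equation}
d_\theta=\theta d-(1-\theta)t.
\end{equation}
Hence \eqref{pairs} is valid for every $d_\theta$.

The constants in the next two sections are independent of $\theta$, $s$ and the solution.

\section{Lower order estimates}\label{low}

\begin{lem}\label{C0}
Let $(u,c)$ solve \eqref{auxeq} with $|u|\le1$.
\begin{enumerate}[\upshape(i)]
\item We have $|c|\le C$.
\item If \eqref{side} holds, then $|u|<1$.
\item If $\theta=0$, then $u\equiv-c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $t_{|_M}$ attain its minimum at $p$ and its maximum at $q$. Then $M$ touches a slice from the future at $p$, and from the past at $q$. Thus
\begin{equation}\label{cbound}
d_\theta(p)\le c\le d_\theta(q),
\end{equation}
which proves (i). For $\theta=0$ this says $-\min u\le c\le-\max u$, which proves (iii).

Suppose that \eqref{side} holds and that $M$ meets $\partial\Om$. By \eqref{side2} it meets both components, so $p\in M_1$ and $q\in M_2$. Since $M$ is acausal, $q\notin J^+(p)$. Hence $d_\theta(p)>d_\theta(q)$, contrary to \eqref{cbound}.
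\end{proof}

\begin{lem}\label{C1}
Solutions $M\subset\bar\Om$ of \eqref{auxeq} satisfy $\tv\le C$.
\end{lem}

\begin{proof}
Let $\varphi(u)=e^{\lambda(u+1)}$ and consider a maximum point of $\log\tv+\varphi(u)$. By \eqref{du} it suffices to show that $\|Du\|<\tv/2$ there, provided $\lambda$ is large. Assume the contrary. We have $\tv_i=-\dot\varphi\tv u_i$, and \eqref{vi} yields
\begin{equation}\label{eigen}
h_{ij}u^iu^j\le-(\dot\varphi-C)\,\tv\,\|Du\|^2.
\end{equation}
Since $\dot\varphi\ge\lambda$, this contradicts convexity in case (K).

In case (H) we infer $\|A\|\ge(\dot\varphi-C)\tv$, and we take the trace of \eqref{vij}. The gradient of $u$, viewed as an ambient vector, has norm at most $C\tv^2$. Therefore $|H_ku^k|\le C\tv^2$ by \eqref{auxeq}, and the Ricci term produced by the Codazzi equation is at most $C\tv^3$. As $|H|\le C$, we obtain
\[
\Delta\tv\ge\tv\|A\|^2-C\tv^2\|A\|-C\tv^3,\qquad \Delta u\ge-C\tv^2.
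\]
At the maximum point it follows that
\begin{align*}
0&\ge\|A\|^2-C\tv\|A\|-C\tv^2-\dot\varphi^2\tv^2+\tfrac14\ddot\varphi\tv^2-C\dot\varphi\tv^2\\
&\ge\big(\tfrac14\ddot\varphi-C\dot\varphi-C\big)\tv^2.
\end{align*}
Because $\ddot\varphi=\lambda\dot\varphi$, this is impossible for large $\lambda$.
\end{proof}

\section{$C^2$-estimates}\label{c2}

The next proof follows \cite[Section 5]{G02}. We include the first order term coming from $\nu$ in the linearized operator, so that \eqref{Kstar} is sufficient.

\begin{lem}\label{C2}
In case \textup{(K)} the principal curvatures of solutions $M\subset\bar\Om$ of \eqref{auxeq} lie in a fixed compact subset of $\varGamma_+$.
\end{lem}

\begin{proof}
By Lemma \ref{C1}, $(x,\nu)$ stays in a compact set. Let $b_k$ be the derivative of $f_\theta$ with respect to $\nu$ in the direction $x_k$, and put
\[
\mathcal Pw=\F^{ij}w_{ij}-b^kw_k,\qquad \mathcal F=\F^{ij}g_{ij}.
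\]
Differentiating \eqref{auxeq} gives $\F^{ij}h_{ij;k}=b^lh_{lk}+O(1)$. We insert this into \eqref{vij}. The resulting term $b^lh_{lk}u^k$ cancels against the same term in $b^l\tv_l$. With \eqref{Kstar}, \eqref{euler} and Remark \ref{chi} we find
\begin{equation}\label{Pv}
\mathcal P\tv\ge\e_1H-C(1+\mathcal F),\qquad \mathcal P\chi\ge c_0\mathcal F-C
\end{equation}
for some $\e_1>0$.

Let $\ka_n$ be the largest principal curvature, let $\lambda,\mu\ge1$, and consider a maximum point of
\[
\log\ka_n+\lambda\tv+\mu\chi.
\]
We may assume $\ka_n\ge1$ there. Choose an orthonormal basis which diagonalizes $h_{ij}$, and extend it by parallel transport along radial geodesics. Then $\log h_{nn}+\lambda\tv+\mu\chi$ is smooth and has a local maximum at the same point.

The Ricci identities, the equations of Gau{\ss} and Codazzi, and \eqref{euler} give
\[
\F^{ij}h_{nn;ij}\ge\F^{ij}h_{ij;nn}-C\ka_n(\ka_n+\mathcal F).
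\]
Differentiating \eqref{auxeq} twice, we get
\[
\F^{ij}h_{ij;nn}+\F^{ij,kl}h_{ij;n}h_{kl;n}\ge b^kh_{nn;k}-C\ka_n^2.
\]
Write $h_{in;n}=h_{nn;i}+R_i$, where $R_i$ is bounded. By \eqref{K},
\[
-\F^{ij,kl}h_{ij;n}h_{kl;n}\ge\ka_n^{-1}\sum_i\F^{ii}(h_{nn;i}+R_i)^2.
\]
These three inequalities imply
\begin{equation}\label{Plog}
\mathcal P\log h_{nn}\ge-C(\ka_n+\mathcal F)-C\ka_n^{-1}\sum_i\F^{ii}\,|(\log h_{nn})_i|.
\end{equation}
At the maximum point, $|(\log h_{nn})_i|\le C\lambda(1+\ka_i)+C\mu$ in view of \eqref{vi}. Combining \eqref{Pv} and \eqref{Plog}, we arrive at
\[
0\ge(\lambda\e_1-C)\ka_n+\big(\mu c_0-C\lambda-C\mu\ka_n^{-1}\big)\mathcal F-C(\lambda+\mu).
\]
Choosing first $\lambda$ and then $\mu$ large, we conclude that $\ka_n$ is bounded at this point, and hence everywhere.

Finally, $F$ has a positive lower bound by \eqref{auxeq} and Lemma \ref{C0}, and it vanishes on $\partial\varGamma_+$.
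\end{proof}

\begin{cor}\label{high}
Fix $0<\alpha<1$. Solutions of \eqref{auxeq} with $|u|\le1$ are uniformly bounded in $C^{4,\alpha}(\so)$.
\end{cor}

\begin{proof}
In case (H) the equation is quasilinear and, by Lemma \ref{C1}, uniformly elliptic, so the H\"older estimate for the gradient applies. In case (K) it is concave and, by Lemma \ref{C2}, uniformly elliptic, so the Evans--Krylov estimate applies. In both cases Schauder theory completes the proof; see \cite[Chapters 6, 13, 17]{GT}.
\end{proof}

\section{Existence of a solution}\label{ex}

\begin{proof}[Proof of Theorem \ref{local}]
We use the Leray--Schauder degree \cite{LS}. As in Li's degree theory \cite{Li}, the equation is made quasilinear by applying a Laplacian to it.

In this proof $D$ and $\Delta$ refer to a fixed metric on $\so$. Write \eqref{auxeq} as $\mathcal G_\theta(u,c)=0$, where $\mathcal G_\theta=\F-f_\theta-c$, and let $a^{ij}[u]$ be the derivative of $\mathcal G_\theta$ with respect to $D_{ij}u$. For admissible $u\in C^{3,\alpha}$ the operator
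\[
Q_u=\big(a^{ij}[u]D_{ij}-1\big)(\Delta-1)\colon C^{4,\alpha}(\so)\to C^{0,\alpha}(\so)
\]
is an isomorphism, since both factors are. In the expression
\[
\mathcal R_\theta(u,c)=Q_uu-(\Delta-1)\mathcal G_\theta(u,c)
\]
the fourth derivatives of $u$ cancel. Thus $\mathcal R_\theta$ is a smooth function of $\theta$, $c$ and the $3$-jet of $u$, and it is defined for $u\in C^{3,\alpha}$.

Let $\mathcal O\subset C^{3,\alpha}(\so)\times\R$ be the bounded open set of pairs $(u,c)$ with space-like graph and
\[
|u|<1,\qquad \tv<L,\qquad |u|_{3,\alpha}+|c|<L,
\]
and, in case (K), with principal curvatures in $(L^{-1},L)$. The map
\[
\mathcal T_{\theta,s}(u,c)=\big(Q_u^{-1}\mathcal R_\theta(u,c),\ c-\ell_s(u)\big)
\]
is continuous and compact on $\bar{\mathcal O}$, jointly with the parameters. A fixed point has $u\in C^{4,\alpha}$ and $(\Delta-1)\mathcal G_\theta(u,c)=0$. Hence the fixed points are exactly the solutions of \eqref{auxeq}, \eqref{side}, and these are smooth. If $L$ is large, then Lemmas \ref{C0}, \ref{C1}, \ref{C2} and Corollary \ref{high} show that none of them lies on $\partial\mathcal O$. Consequently
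\begin{equation}\label{deg}
\deg(\operatorname{id}-\mathcal T_{\theta,s},\mathcal O,0)
\end{equation}
does not depend on $\theta\in[0,1]$ or $s\in(-1,1)$.

We compute it for $\theta=s=0$. Fix $x_0\in\so$ and deform $\ell_0(u)$ linearly into $u(x_0)$. By Lemma \ref{C0}(iii), $(0,0)$ is the only fixed point during this deformation. The resulting map is differentiable. If $(\phi,\dot c)$ is fixed by its derivative at $(0,0)$, then $\phi\in C^{4,\alpha}$, $\phi(x_0)=0$, and $(\phi,\dot c)$ solves the linearization of $\mathcal G_0=0$. Since $\mathcal G_0(u,c)=-u-c$ for constant $u$, this linearization has the form
\[
a^{ij}D_{ij}\phi+a^iD_i\phi-\phi-\dot c=0.
\]
The maximum principle gives $\phi\equiv-\dot c$, and then $\phi=0$ and $\dot c=0$. Thus the fixed point is non-degenerate, and the degree \eqref{deg} is $\pm1$.

Now take $\theta=1$. Since the degree is not zero, the continuation theorem of \cite{LS} provides a connected set of fixed points in $[-s_0,s_0]\times\mathcal O$ which contains points with $s=-s_0$ and with $s=s_0$. A solution with parameter $s$ meets $\{t=s\}$, and the theorem is proved.
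\end{proof}

\begin{proof}[Proof that \textup{(i)} implies \textup{(ii)} and \textup{(iii)} in Theorem \ref{main}]
Take $T$ from Lemma \ref{tall} and replace $t$ by $t/T$. Then \eqref{pairs} is void, for every conformal metric and every $f$. Now apply Theorem \ref{local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nec}]
If there is no CMC Cauchy hypersurface, then there is a null line. Galloway's null splitting theorem \cite{Ga} states that, under null completeness and the null energy condition, a null line is contained in a smooth, closed, achronal, totally geodesic null hypersurface.

The null generic condition says that the curvature operator on $\dot\gamma^\perp/\dot\gamma$ does not vanish identically along any inextendible null geodesic $\gamma$. Together with the other two assumptions it implies that each such geodesic has a pair of conjugate points, and therefore is not achronal \cite[Propositions 4.4.5 and 4.5.12]{HE}.
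\end{proof}

\begin{proof}[Proof of Corollary \ref{unordered}]
If $V\ne\emptyset$, then \eqref{pairs} is void. Let $Z\subset V$ be compact. For $s_0$ close to $1$ we have $\{t=\pm s_0\}\subset I^\pm(p)$ for all $p\in Z$. The connected set of Theorem \ref{local} then contains one graph lying strictly above $Z$ and one lying strictly below $Z$.

Taking $Z=\{p\}$ proves (i). If \eqref{bartnik} holds, then $p\in V$ after $t$ has been divided by a large constant.

For (ii) take $Z=M_+\cup M_-$, where $M_\pm=\graph u_\pm$. By connectedness, one solution satisfies $\min(u-u_+)=0$. It touches $M_+$ from the future, and so it has $c\ge0$. Likewise a solution with $\max(u-u_-)=0$ has $c\le0$. Hence some solution has $c=0$. For semilinear equations at resonance, this way of using unordered barriers goes back to \cite{AAM}.
\end{proof}

\section{Manifolds with a null line}\label{conv}

Let $N$ contain a null line $\gamma$. We shall make $H$ positive at some point of every Cauchy hypersurface in $I^-(\gamma)$, and negative at some point in $I^+(\gamma)$. These two sets are disjoint because $\gamma$ is achronal. The idea of opposing an expanding and a contracting region comes from Bartnik's example \cite{Ba88}.

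Throughout this section $\na$, $\Box$, $\spd\cdot\cdot$ and $\nnorm\cdot$ refer to the representative
\[
\bar g=-dt^2+\sigma_{ij}(t,x)\,dx^idx^j
\]
of the conformal class, and $H_\psi$ denotes the mean curvature in the metric $e^{2\psi}\bar g$. For a function $w$ with past directed time-like gradient put $|\na w|^2=-\spd{\na w}{\na w}$ and
\begin{equation}
\mathcal Lw=\Box w+|\na w|^{-2}\,\na^2w(\na w,\na w).
\end{equation}
Suppose that $w_{|_M}$ has a local minimum. At that point $\nu=-\na w/|\na w|$ and $0\le\Delta_Mw=\mathcal Lw+|\na w|H_0$. Since $e^\psi H_\psi=H_0+n\psi_\alpha\nu^\alpha$, we obtain there
\begin{equation}\label{touch}
|\na w|\,e^\psi H_\psi\ge-\mathcal Lw-n\spd{\na\psi}{\na w}.
\end{equation}

\subsection{The light cones of an observer}
A point of $I^-(\gamma)$ lies in the chronological past of all sufficiently late points of $\gamma$. We can therefore choose $p_j\in I^-(\gamma)$ with $p_{j+1}\in I^+(p_j)$ and $t(p_j)\to\infty$. Joining these points, rounding off the corners and extending to the past, we obtain a smooth time-like curve $\xi\colon\R\to I^-(\gamma)$ with $t(\xi(s))=s$. On the set
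\[
P=I^-(\xi)\subset I^-(\gamma)
\]
define
\[
\rho(x)=\min\{s\colon x\in J^-(\xi(s))\}.
\]
Then $\rho\ge t$, $\{\rho\le s\}=J^-(\xi(s))$ and $\{\rho<s\}=I^-(\xi(s))$. Hence $\rho$ is continuous, and the sets $\{|t|\le k,\ \rho\le s\}$ are compact subsets of $P$.

The function $\rho$ need not be smooth, so we use support functions in the manner of Calabi. The point of the next lemma is that the bound in \eqref{box} does not deteriorate near $\partial P$.

\begin{lem}\label{support}
There are non-decreasing functions $A,B\colon[0,\infty)\to[1,\infty)$ with the following property. Near any $x\in P$ with $\rho(x)\ge t(x)+1$ there is a smooth function $r\ge\rho$ with $r(x)=\rho(x)$ and $\spd{\na r}{\na r}\equiv0$, such that at $x$, with $l=-\spd{\na r}{\na t}$,
\begin{gather}
|\Box r|\le A(|t|)\,l,\label{box}\\
B^{-1}\le l\le B,\qquad\nnorm{\na^2r}\le B,\qquad\text{where } B=B(\max(|t|,|\rho|)).\label{rough}
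\end{gather}
\end{lem}

\begin{proof}
For each integer $k\ge1$ choose $0<\delta_k\le\frac12$ so small that every future directed null geodesic segment which starts in $\{|t|\le k\}$, and along which $t$ increases by at most $\delta_k$, lies in one of finitely many compact subsets of convex normal neighbourhoods.

Let such a segment run from $y$ to $y'$, with an increment of $t$ between $\delta_k/2$ and $\delta_k$. Let $\omega$ be a curve through $y'$ which is either a coordinate line $\R\times\{x'\}$ or $\xi$, parametrized by $t$. Consider the equation
\[
\big\langle\exp_z^{-1}\omega(\vartheta),\exp_z^{-1}\omega(\vartheta)\big\rangle=0.
\]
At $z=y$, $\vartheta=t(y')$, its derivative with respect to $\vartheta$ is twice the scalar product of a future directed null vector and $\dot\omega$, and so it is negative. The equation therefore defines a smooth function $\vartheta(z)$ near $y$, the time at which light from $z$ arrives at $\omega$. Its gradient is a negative multiple of $\exp_z^{-1}\omega(\vartheta)$, hence null and past directed. By compactness, the first two derivatives of $\vartheta$ at $y$, as well as $1/\partial_t\vartheta$, are bounded in terms of $k$.

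Now let $k$ and $k'$ be the least positive integers with $k\ge|t(x)|$ and $k'\ge\max(|t(x)|,|\rho(x)|)$. The point $x$ is joined to $\xi(\rho(x))$ by a null geodesic. Cut off a first piece on which $t$ increases by $\delta_k$. On the remainder $t$ increases by at least $\frac12$, so it can be divided into at most $4k'/\delta_{k'}$ pieces with increments between $\delta_{k'}/2$ and $\delta_{k'}$. At each division point take the coordinate line, and at the end point take $\xi$.

Composing the arrival times gives a function $r=\varTheta\circ\vartheta$ near $x$. Here $\vartheta$ belongs to the first piece, and $\varTheta$ is a function of one variable for which $\dot\varTheta>0$, $1/\dot\varTheta$ and $|\ddot\varTheta|$ are bounded in terms of $k'$ at $\vartheta(x)$. Each $z$ near $x$ is joined to $\xi(r(z))$ by a broken null geodesic, so $r\ge\rho$, with equality at $x$. The bounds \eqref{rough} follow from the chain rule. Finally, since $\na\vartheta$ is null,
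\[
\Box r=\dot\varTheta\,\Box\vartheta,\qquad l=\dot\varTheta\,\partial_t\vartheta,
\]
and the quotient is bounded in terms of $k$ alone.
\end{proof}

We fix one such $r$ for each $x$.

\subsection{A comparison function}
Fix a smooth, positive, non-increasing function $\e$ on $\R$ such that
\begin{equation}\label{eps}
\e(s)B(s)^3\to0,\qquad\dot\e(s)\to0,\qquad\ddot\e(s)\to0\qquad(s\to\infty).
\end{equation}
Such a function is obtained by mollifying a step function which decreases sufficiently fast. Fix also a smooth function $\eta$ with $0\le\dot\eta\le1$, $\eta(s)=2$ for $s\le1$, and $\eta(s)=s$ for $s\ge3$. For any smooth function $G$ on $\R$ with
\begin{equation}\label{G}
G<0,\qquad\dot G>0,\qquad\ddot G\le0
\end{equation}
we define on $P$
\begin{equation}
m=t+\eta(\rho-t),\qquad w=m+\e(m)G(t).
\end{equation}
Note that $m\ge\rho$, and that $w$ is non-decreasing in $\rho$ for fixed $t$. Given $x\in P$, let $\tw$ be the function obtained by replacing $\rho$ by the support function $r$ at $x$. If $\rho(x)<t(x)+1$, simply put $\tw=w$. In both cases $\tw$ is smooth near $x$, $\tw\ge w$, and $\tw(x)=w(x)$. All derivatives of $\tw$ will be evaluated at $x$. With
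\[
a=1+\dot\e G\ge1,\qquad b=\e\dot G>0
\]
we have
\[
\na\tw=a\big((1-\dot\eta)\na t+\dot\eta\na r\big)+b\na t.
\]
This vector is time-like and past directed, and we put $\beta=-\spd{\na\tw}{\na t}>0$.

\begin{lem}\label{comparison}
There is a smooth positive function $A_1(t)$, independent of $G$, such that the following holds for every $G$ satisfying \eqref{G}.
\begin{enumerate}[\upshape(i)]
\item For every space-like Cauchy hypersurface $M$, the function $w$ attains its minimum on $M\cap P$.
\item If $x$ varies in a compact subset of $P$, then $\na\tw$ stays in a compact set of time-like vectors, and $\mathcal L\tw$ is bounded.
\item For every $k$ there is $m_k$ such that
\begin{equation}\label{key}
\mathcal L\tw\le\Big(A_1+\frac{\ddot G}{6\dot G}\Big)\beta\qquad\text{in }\{|t|\le k,\ \rho\ge m_k\}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(i) The set $M\cap P$ is not empty, since $\xi$ meets $M$. On $M$ the function $t$ is bounded, so $w\to\infty$ as $\rho\to\infty$. Hence the sublevel sets of $w$ in $M\cap P$ are compact.

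(ii) This follows from \eqref{rough}, because $b$ has a positive lower bound on compact subsets of $P$.

(iii) Let $|t|\le k$ and $\rho>k+3$. Then $\tw=r+\e(r)G(t)$ near $x$, and $B=B(\rho)$ in \eqref{rough}. We have
\[
\na\tw=a\na r+b\na t,\qquad\beta=al+b,\qquad|\na\tw|^2=bW,\quad W:=2al+b,
\]
and
\[
\na^2\tw=a\na^2r+b\na^2t+\ddot\e G\,dr\otimes dr+\dot\e\dot G\,(dr\otimes dt+dt\otimes dr)+\e\ddot G\,dt\otimes dt.
\]
Both $\na r$ and $\na t$ have constant length, so $\na^2r(\na r,\cdot)=0$ and $\na^2t(\na t,\cdot)=0$. Using also $\spd{\na r}{\na\tw}=-bl$ and $\beta^2-bW=a^2l^2$, we find
\begin{equation}\label{formula}
\begin{aligned}
\mathcal L\tw={}&a\Box r+b\Box t+\frac{a^2}W\na^2t(\na r,\na r)\\
&+\frac{ab}W\na^2r(\na t,\na t)+\frac{l^2}W\big(\ddot\e Gb-2a\dot\e\dot G\big)\\
&+\frac{a^2l^2}W\,\frac{\ddot G}{\dot G}.
\end{aligned}
\end{equation}

By \eqref{box} and $\nnorm{\na r}=\sqrt2\,l$, the first line is at most $(A_1(t)-1)\beta$ for a smooth function $A_1\ge1$ which depends only on $A$ and $\na^2t$. Since $\beta\ge l\ge B^{-1}$, the second line is at most
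\[
\big(bB^3+|\ddot\e G|\,b+|\dot\e|\,\dot G\big)\beta.
\]
By \eqref{eps}, the bracket is less than $1$ if $\rho$ is large, and then also $b\le B^{-1}\le al$. The last inequality implies $a^2l^2/W\ge al/3\ge\beta/6$. As $\ddot G\le0$, \eqref{key} follows.
\end{proof}

At a minimum point as in (i), $\tw_{|_M}$ has a local minimum, so \eqref{touch} is valid for $\tw$. Observe also that for any smooth function $\varLambda\ge1$ on $\R$,
\begin{equation}\label{GL}
G(t)=-\int_t^\infty\exp\Big(-6\int_1^s\varLambda\Big)\,ds
\end{equation}
satisfies \eqref{G} and $\ddot G/(6\dot G)=-\varLambda$. Its values on $[1,\infty)$ depend only on those of $\varLambda$ on $[1,\infty)$.

Everything in this section can be repeated with the opposite time orientation. This yields a set $P'\subset I^+(\gamma)$, disjoint from $P$, and upper bounds for the mean curvature at a point of $M\cap P'$.

\subsection{End of the proof of Theorem \ref{main}}

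\begin{proof}[Failure of \textup{(iii)}]
Let $e^{2\psi}\bar g$ be the given metric. Since $\nnorm{\na\tw}\le\sqrt2\,\beta$, we can choose $\varLambda$ in \eqref{GL} so large that, by \eqref{key},
\[
\mathcal L\tw+n\spd{\na\psi}{\na\tw}<0
\]
holds in $P$ outside the set
\[
E=\bigcup_{k\ge1}\{k-1\le|t|\le k,\ \rho\le m_k\}.
\]
This set is closed in $N$ and contained in $P$. The lower bound for $H_\psi$ given by \eqref{touch} is positive in $P\setminus E$, and it is locally bounded on $E$ by Lemma \ref{comparison}(ii). Hence there is a smooth function $f_1\le0$, supported in $P$, which is strictly smaller than this bound throughout $P$. Then every space-like Cauchy hypersurface has a point in $P$ where $H_\psi>f_1$.

In the same way we find $f_2\ge0$, supported in $P'$, such that $H_\psi<f_2$ at some point of $M\cap P'$. For $f=f_1+f_2$ the function $H_\psi-f$ takes both signs on every $M$, and so it is never constant.
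\end{proof}

\begin{proof}[Failure of \textup{(ii)}]
We construct $\psi\in C^\infty(N)$ and $G$ such that
\begin{equation}\label{goal}
\mathcal L\tw+n\spd{\na\psi}{\na\tw}<0\qquad\text{in all of }P,
\end{equation}
and such that the time-reversed inequality holds in $P'$. By \eqref{touch} and Lemma \ref{comparison}(i), $H_\psi$ then takes both signs on every space-like Cauchy hypersurface.

\emph{Step 1.} We require that $\varLambda=A_1+1$ on $[1,\infty)$. This determines $w$ in $\{t\ge1\}$. By Lemma \ref{comparison}(ii) and (iii) there is a continuous function $C_1(t)$ with
\[
\mathcal L\tw\le C_1(t)\beta\qquad\text{in }P\cap\{t\ge1\}.
\]
Time reversal gives a corresponding function $C_1'(t)$ for $P'\cap\{t\le-1\}$. Choose a smooth function $\varPsi(t)$ such that
\[
t\dot\varPsi\ge0\ \text{ on }\R,\qquad n\dot\varPsi>C_1\ \text{ for }t\ge1,\qquad -n\dot\varPsi>C_1'\ \text{ for }t\le-1.
\]

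\emph{Step 2.} Extend $\varLambda$ smoothly to $\R$ so that
\[
\varLambda\ge A_1+1+n\max(-\dot\varPsi,0).
\]
This is possible because $\dot\varPsi\ge0$ for $t\ge0$. Since $\spd{\na\varPsi(t)}{\na\tw}=-\dot\varPsi\beta$, Step 1 and \eqref{key} show that $\psi=\varPsi(t)$ satisfies \eqref{goal} outside the compact sets
\[
E_k=\{-k\le t\le2-k,\ \rho\le m_k\}\subset P,\qquad k\ge1.
\]

\emph{Step 3.} The set $P$ is open, connected and causally convex, and hence globally hyperbolic. By \cite{BS} it has a Cauchy temporal function $\tau\colon P\to\R$. We claim that $\tau\to\infty$ at every $y\in\partial P$. Indeed, the part of the coordinate line below $y$ lies in $P$ and is future inextendible there, so $\tau\to\infty$ along it. The chronological future of each of its points is a neighbourhood of $y$, and the claim follows.

Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,0]$ and $\dot\zeta>0$ on $(0,\infty)$. Choose $\tau_k$ such that $\tau<\tau_k$ on $E_k$, and set
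\[
\phi_k=-\zeta(\tau_k-\tau)\,\zeta(3-k-t).
\]
By the claim, $\phi_k$ extends by zero to a smooth function on $N$ which is supported in $P\cap\{t\le3-k\}$. Its differential is a non-negative combination of $d\tau$ and $dt$, with positive coefficients on $E_k$. Therefore $\spd{\na\phi_k}{\na\tw}\le0$ in $P$, and by Lemma \ref{comparison}(ii) this product has a negative upper bound on $E_k$, where $\mathcal L\tw$ and $\beta$ are bounded. The sum
\[
\psi_1=\sum_{k\ge1}\lambda_k\phi_k
\]
is locally finite. If the constants $\lambda_k>0$ are large enough, then $\varPsi(t)+\psi_1$ satisfies \eqref{goal}.

Steps 2 and 3 with the opposite time orientation, and with the same $\varPsi$, give a function $\psi_2$ supported in $P'$. Since $P\cap P'=\emptyset$, the function $\psi=\varPsi(t)+\psi_1+\psi_2$ has both required properties.
\end{proof}

\end{document}
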